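\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\DeclareMathOperator*{\colim}{\mathsf{colim}}
\newcommand{\Map}{\mathsf{Map}}
\newcommand{\PShv}{\mathsf{PShv}}
\newcommand{\Shv}{\mathsf{Shv}}
\newcommand{\Cat}{\mathsf{Cat}}
\newcommand{\fCat}{\mathsf{fCat}}
\newcommand{\adj}{\mathsf{adj}}
\newcommand{\Adj}{\mathsf{Adj}}
\newcommand{\Tr}{\mathsf{Tr}}
\newcommand{\Sur}{\mathsf{Sur}}
\newcommand{\Tang}{\mathsf{Tang}}
\newcommand{\Bord}{\mathsf{Bord}}
\newcommand{\Th}{\mathsf{Th}}
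\newcommand{\fr}{\mathsf{fr}}
\newcommand{\op}{\mathsf{op}}
\newcommand{\Sing}{\mathsf{Sing}}
\newcommand{\bD}{\mathbf{\Delta}}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\FF}{\mathbb F}
\newcommand{\sO}{\mathsf O}
\newcommand{\sBO}{\mathsf{BO}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}

\begin{document}

\title{Flagged dagger categories and the unitary cobordism hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that flagged dagger $(\infty,n)$-categories are equivalent to Segal sheaves on a category of smooth transversal maps.
We deduce the unitary cobordism hypothesis, in every dimension and for every stable structure, together with its version for tangles.
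The definition of a dagger $(\infty,n)$-category refers to actions of orthogonal groups on higher categories with adjoints, and we construct these actions.
We do not assume the cobordism hypothesis.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A unitary structure on a higher category comes with a notion of sameness that is finer than equivalence.
The underlying $(\infty,n)$-category forgets, for instance:
\begin{itemize}
\item which linear isomorphisms between Hilbert spaces are unitary;
\item which invertible cobordisms come from diffeomorphisms;
\item which Hermitian pairings on a state space are positive.
\end{itemize}
The flagged $(\infty,n)$-categories of Ayala--Francis~\cite{AF} can retain such information.
Building on them, Ferrer et al.~\cite{Dag} proposed a definition of dagger $(\infty,n)$-categories, and defined a unitary, or reflection-positive, fully extended topological field theory to be a dagger functor out of a bordism category.
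In the presence of adjoints their definition depends on a conjectural group action, and they present their statements as conjectures.

We make the smooth version of this definition unconditional, identify the resulting objects geometrically, and classify the resulting field theories.
Informally, the results are these.
\begin{enumerate}
\item (Theorem~\ref{main1})
A flag $\cC_0\to\dots\to\cC_n$ of higher categories with adjoints, coherently invariant under orthogonal groups, is the same thing as a Segal sheaf whose cells can be pulled back along all smooth transversal maps.
\item (Theorem~\ref{main2})
The stably framed bordism category is the free symmetric monoidal flagged dagger $(\infty,n)$-category on one object.
Unitary theories with other stable structures are homotopy fixed points for an action of the stable orthogonal group.
\item (Corollary~\ref{maincor})
Unitary theories valued in a spectrum are maps out of a Thom spectrum.
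\end{enumerate}

\subsection*{Conventions}
Our foundations are those of~\cite{HTT}.
An \emph{$n$-fold Segal space} is a presheaf $Z$ on $\bD^n$ that is Segal in each variable and for which each $Z(q_1,\dots,q_{k-1},0,-)$ is essentially constant.
These are equivalent to Segal sheaves on $\mathbf\Theta_n$~\cite{Hau}.
The complete ones form $\Cat_n$, and $Z\to\widehat Z$ denotes completion.
We write $\Delta^p$ for the presheaf represented by $p\in\NN^n$.
When $p=(1,\dots,1,0,\dots,0)$ has $j$ ones we write $\square^j$ instead, and $\partial\square^j$ for the union of its proper faces.
Thus $Z(\square^j)\to Z(\partial\square^j)$ takes a $j$-morphism to its source and target.

A map $Z'\to Z$ of $n$-fold Segal spaces is \emph{$j$-surjective} if
\[
Z'(\square^j)\longrightarrow Z'(\partial\square^j)\underset{Z(\partial\square^j)}\times Z(\square^j)
\]
is surjective on components.
It is \emph{dense} if it is $j$-surjective for $j<n$ and the displayed map is an equivalence for $j=n$.
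We use two known facts.
\begin{itemize}
\item[(A)]
The map $Z\to\widehat Z$ is dense, and a dense map induces an equivalence on completions.
This is the iterated form of the statement that completion inverts exactly the fully faithful and essentially surjective functors; see~\cite[\S5]{GH}.
\item[(B)]
Let $\Adj$ be the walking adjunction~\cite{SS}.
For an $(\infty,2)$-category $\cC$, restriction along either generating $1$-morphism is a monomorphism $\Map(\Adj,\cC)\to\cC(\square^1)$.
The two images consist of the left adjoints and of the right adjoints~\cite[\S4.4]{RV}.
\end{itemize}
Let $\Cat_n^{\adj}\subset\Cat_n$ consist of those objects in which every $j$-morphism with $0<j<n$ has both adjoints.
By~(B) it is a localization of $\PShv(\bD^n)$, and we call the maps this localization inverts \emph{$\adj$-equivalences}.
They include the \emph{Segal equivalences}, meaning the maps inverted by every $n$-fold Segal space.

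\begin{observation}\label{levelwise}
For $\cC\in\Cat_n^{\adj}$, each $\cC(q,-)$ belongs to $\Cat_{n-1}^{\adj}$, because it lies over a space with fibers that are products of hom-categories.
So $Z'\to Z$ is an $\adj$-equivalence whenever each $Z'(q,-)\to Z(q,-)$ is one.
\end{observation}

Spaces of smooth maps carry the weak $C^\infty$ topology, and an equivalence of topological spaces means a weak homotopy equivalence.
We say that a lift along a map is a \emph{convex choice} if lifts of compact families exist locally and can be combined by partitions of unity.
Such a map is an equivalence.
Finally, $E_j\subset\RR^n$ is the span of the first $j$ coordinate vectors.

\subsection{Setup and main results}

For $p\in\NN^k$, put
\[
Q_p=\prod_i[0,p_i]\qquad\text{and}\qquad U_p=\prod_i\bigl(-\tfrac14,p_i+\tfrac14\bigr).
\]
For $x\in U_p$, let $\ell(x)$ be the largest $l$ such that each of $x_1,\dots,x_l$ has distance at least $\frac14$ from $\ZZ$.
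Let $\Lambda_x$ be the set of nonzero covectors in the span of $dx_1,\dots,dx_{\ell(x)}$.
One should picture $U_p$ as a thickened string diagram, in which $x$ lies on a stratum of codimension $\ell(x)$.

\begin{definition}
A smooth map $f\colon U_q\to U_p$ is \emph{transversal} if $\xi\circ df_x\in\Lambda_x$ for all $x$ and all $\xi\in\Lambda_{f(x)}$.
The topological category $\Tr_n$ has as objects the $p\in\NN^k$ with $0\leq k\leq n$, and as morphisms the transversal maps.
\end{definition}

For $k=1$, a transversal map with positive derivative determines a map $[q]\to[p]$ by rounding, and those with a given rounding form a nonempty convex set.
Products of such maps therefore define a functor $j\colon\bD^n\to\Tr_n$.
If $p_k=0$, the projection $U_p\to U_{(p_1,\dots,p_{k-1})}$ is an equivalence in $\Tr_n$.
In particular $j$ is essentially surjective.

\begin{definition}
The $\infty$-category $\Shv(\Tr_n)\subset\PShv(\Tr_n)$ of \emph{Segal sheaves} consists of those $\cG$ for which $j^\ast\cG$ is an $n$-fold Segal space.
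\end{definition}

Let $\Sur_n$ be the topological category of the vector spaces $\RR^0,\dots,\RR^n$ and linear surjections.
Its opposite is equivalent to the category of Euclidean spaces of dimension at most $n$ and isometric embeddings.
The following is needed before dagger categories can be defined; we construct it in~\S\ref{sec.actions}.

\begin{prop}\label{action}
There is a functor from $\Sur_n$ to $\infty$-categories with value $\Cat_k^{\adj}$ on $\RR^k$.
It carries the standard projection $\RR^k\to\RR^l$ to the functor $\cC\mapsto\cC_{\leq l}$ of maximal $(\infty,l)$-subcategories.
The resulting action of $\sO(k)$ on $\Cat_k^{\adj}$ extends the action of $\sO(1)^k$ by opposites.
\end{prop}

\begin{definition}\label{def.dagger}
Let $\Gamma_n$ be the $\infty$-category of sections of the Cartesian fibration over $\Sur_n^{\op}$ classified by this functor.
A section $\cC_\bullet$ is a \emph{flagged dagger $(\infty,n)$-category} if $\cC_k\to(\cC_l)_{\leq k}$ is $j$-surjective for all $j\leq k\leq l$.
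These form a full $\infty$-subcategory $\fCat_n^\dagger\subset\Gamma_n$.
\end{definition}

Such an object is a flagged $(\infty,n)$-category in the sense of~\cite{AF}, in which $\cC_k$ has adjoints and is a homotopy fixed point for $\sO(k)$.
Each map $\cC_k\to(\cC_l)_{\leq k}$ is $\sO(k)\times\sO(l-k)$-equivariant, with $\sO(l-k)$ acting trivially on $\cC_k$, and these data are coherent.
This is the definition proposed in~\cite[\S5]{Dag}, with orthogonal groups in place of piecewise linear ones.

\begin{example}
For $n=1$, we have an $\infty$-category $\cC_1$ with an anti-involution, and a map $\cC_0\to(\cC_1^\simeq)^{h\sO(1)}$ that reaches every object.
Finite-dimensional complex vector spaces, with $\cC_0$ the groupoid of Hilbert spaces and unitary maps, are an example.
See~\cite{StSt} for the comparison with ordinary dagger categories.
\end{example}

We prove our first main result in~\S\ref{sec.main1}.

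\begin{theorem}\label{main1}
For every $n\geq0$ there is an equivalence of $\infty$-categories
\[
\Shv(\Tr_n)\xrightarrow{~\simeq~}\fCat_n^\dagger .
\]
It carries $\cG$ to a flag whose $k$-th term is the completion of the restriction of $j^\ast\cG$ to $\bD^k$.
\end{theorem}

We identify the two sides from now on.
The \emph{space of objects} of $\cG$ is $\cG(0)=\cC_0$; its paths are the unitary equivalences.

Let $\nu$ be a Euclidean vector bundle of rank $k$ over a manifold $B$.
Let $\Th(\nu)=\nu\cup\{\infty\}$, where the sets $\{|v|>R\}$ are the basic neighborhoods of $\infty$.
On $\Th(\nu)$, let $\Lambda$ consist of the nonzero conormal covectors of the zero section.
Maps to $\Th(\nu)$ are required to be continuous, and smooth where they are finite.
They carry the compact-open topology, refined by $C^\infty$ convergence on compact sets where they are finite.

\begin{definition}
The pointed presheaf $\Tang_N^\nu$ on $\Tr_N$ assigns to $p$ the space of transversal maps $U_p\to\Th(\nu)$.
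\end{definition}

By the Pontryagin--Thom construction, $j^\ast\Tang^\nu_N$ is the usual $N$-fold Segal space of codimension $k$ submanifolds of boxes with normal structure $\nu$, as in~\cite[\S\S2.2, 4.4]{Lur} and~\cite{CS}; see also Lemma~\ref{collar}.
So $\Tang_N^\nu$ is a flagged dagger $(\infty,N)$-category.
For an arbitrary space $B$ over $\sBO(k)$, we define $\Tang_N^B$ as the filtered colimit over the finite complexes mapping to $B$, each replaced by a manifold.

For a pointed $\cG\in\Shv(\Tr_N)$, let $\Omega\cG\in\Shv(\Tr_{N-1})$ be the fiber of $\cG(1,-)\to\cG(0,-)^2$ over the base point.
Its flag consists of the endomorphism categories of the base point in $\cC_1,\dots,\cC_N$.

\begin{definition}
A \emph{dagger tower} of dimension $n$ is a sequence of pointed objects $\cG^k\in\fCat^\dagger_{n+k}$, for $k\geq0$, with equivalences $\cG^k\simeq\Omega\cG^{k+1}$.
It is a \emph{symmetric monoidal} flagged dagger $(\infty,n)$-category if $\cG^k(\square^j)\simeq\ast$ for $j<k$.
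\end{definition}

Fix a map $B\to\sBO$, and put $B_k=B\times_{\sBO}\sBO(k)$.
Smashing with a collapse map $U_1\to\RR\cup\{\infty\}$ that is finite exactly on $(\frac14,\frac34)$ defines $\Tang_N^\nu\to\Omega\Tang_{N+1}^{\RR\oplus\nu}$.
The \emph{bordism tower} $\Bord_n^B$ has $k$-th term
\[
\colim_m\ \Omega^m\Tang_{n+k+m}^{B_{k+m}} .
\]
It is symmetric monoidal, and its zeroth term is the $n$-fold Segal space of bordisms with stable normal $B$-structure.
Following~\cite[\S6]{Dag}, a \emph{unitary field theory} is a map of towers out of $\Bord_n^B$.
We prove our second main result in~\S\ref{sec.main2}.

\begin{theorem}[Unitary cobordism hypothesis]\label{main2}
\begin{enumerate}
\item[]
\item
Let $\cG$ be a pointed flagged dagger $(\infty,N)$-category, and let $k\leq N$.
Evaluation on a positively framed point is an equivalence
\[
\Map_\ast\bigl(\Tang_N^{\RR^k},\cG\bigr)\xrightarrow{~\simeq~}(\Omega^k\cG)(0).
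\]
So $\sO(k)$ acts on this space.
For $B$ over $\sBO(k)$, the space $\Map_\ast(\Tang_N^B,\cG)$ is the space of sections over $B$ of the associated local system.
\item
Let $\cG$ be a dagger tower of dimension $n$.
The stable orthogonal group $\sO$ acts on its space of objects $\cG^0(0)$.
For $B\to\sBO$ with associated principal bundle $\widetilde B$, there is a natural equivalence
\[
\Map\bigl(\Bord_n^B,\cG\bigr)\simeq\Map_{\sO}\bigl(\widetilde B,\cG^0(0)\bigr).
\]
In particular, the stably framed bordism tower is free on one object.
\end{enumerate}
\end{theorem}

\begin{remark}
Theorem~\ref{main2} concerns the bordism category before completion.
The spaces of cells of the free object are moduli spaces of manifolds, in each dimension up to $n$.
So the universal property retains the diffeomorphism types that completion loses.
\end{remark}

\begin{remark}[Earlier work]
Theorem~\ref{main1} is a dagger counterpart of the main theorem of~\cite{AF}, and its formal outline is taken from there.
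That normally framed tangles should be free among higher categories with duals at all levels is the original hypothesis of Baez--Dolan~\cite{BD}.
The formulation for dagger categories and stable framings has been announced in lectures, as work in progress, by Johnson-Freyd, Krulewski, M\"uller and Stehouwer; we know of no published proof.
Sheaves on transversal maps were proposed as a definition of higher categories with duals by Woolf~\cite{Wo} and Smyth--Woolf~\cite{SW}, who verify a tangle hypothesis within that definition.
The disk-like categories of~\cite{MW} are similar in spirit.
Theorem~\ref{main1} connects this kind of definition to the standard theory of $(\infty,n)$-categories.

The action in Proposition~\ref{action} was suggested by Lurie~\cite[\S4.4]{Lur}, and~\cite{AF3} constructs related symmetries of rigid braided categories.
Our construction rests on Lemma~\ref{free}, which is an instance of the tangle hypothesis with singularities.
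For the ordinary cobordism hypothesis, see the outline in~\cite{Lur}, the conditional proof in~\cite{AF2}, and~\cite{GP2}; we use none of these.
The cutting argument of~\S\ref{sec.locality} is in the tradition of~\cite{GMTW} and of the locality theorem of~\cite{GP}.
The geometric input to~\S\ref{sec.compress} is a form of Gromov's directed embedding theorem, closely related to the compression theorem of~\cite{RS}.
\end{remark}

\subsection{A corollary}
A constant presheaf on $\Tr_N$ is a Segal sheaf.
So a spectrum $\cE$ determines a dagger tower of each dimension $n$, with $k$-th term constant at $\Omega^\infty\Sigma^k\cE$.
We deduce the following in~\S\ref{sec.cor}.

\begin{cor}\label{maincor}
Let $MB$ be the Thom spectrum of $B\to\sBO$.
For every $n$, there is an equivalence $\Map(\Bord_n^B,\cE)\simeq\Map(MB,\cE)$.
\end{cor}

Freed--Hopkins~\cite{FH} arrive at maps out of $MB$ from a notion of positivity designed for invertible theories.
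Corollary~\ref{maincor} obtains such maps from the general definition.

\subsection{A problem}
We treat only orthogonal groups and smooth manifolds.
It is conjectured in~\cite{Dag} that the full automorphism group of $\Cat_n^{\adj}$ is $\mathsf{PL}(n)$, and we do not prove this.

\begin{problem}
Establish piecewise linear versions of Theorems~\ref{main1} and~\ref{main2}.
\end{problem}

\section{Comparing Segal sheaves and flagged dagger categories}
We construct the actions, and an adjunction between $\PShv(\Tr_n)$ and $\Gamma_n$.
Three geometric lemmas are stated here and proved later.

\subsection{An interpolating category}

\begin{definition}
The topological category $\Tr_n^{\fr}$ has the same objects as $\Tr_n$.
A morphism from $q\in\NN^k$ to $p\in\NN^l$ is a transversal map $f$ with a \emph{framing}.
This is a Moore path $(A_\tau)_{0\leq\tau\leq r}$ of continuous maps $U_q\to\mathsf{Hom}(\RR^k,\RR^l)$ such that:
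\begin{itemize}
\item $A_0=df$, and $A_r$ is a constant surjection;
\item $\xi A_\tau(x)\neq0$ for all $\tau$, all $x$, and all $\xi\in\Lambda_{f(x)}$.
\end{itemize}
The composite $(g,A')\circ(f,A)$ is $gf$, framed by $dg\cdot A_\tau$ followed by $A'_\tau\cdot A_r$.
\end{definition}

We normalize $r=1$ whenever composition is not at issue; this does not change homotopy types.
There are functors
\[
\Tr_n\xleftarrow{~u~}\Tr_n^{\fr}\xrightarrow{~\pi~}\Sur_n,
\qquad u(f,A)=f,\quad\pi(f,A)=A_r .
\]
Let $\mathsf T_k$ be the subcategory on the objects $p\in\NN^k$ and the morphisms with $A_r=I$.
Inside it, consider the morphisms for which $f$ is a product of one-dimensional transversal maps with positive derivative and each $A_\tau$ is positive diagonal.
They form a subcategory equivalent to $\bD^k$.
We obtain essentially surjective functors $j_k\colon\bD^k\to\mathsf T_k$, with $uj_n=j$.

\begin{lemma}\label{cart}
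The functor $\pi$ is a Cartesian fibration with fibers $\mathsf T_k$.
Its monodromy along a standard projection is $p\mapsto(p,0,\dots,0)$, compatibly with the functors $j_k$.
Each $j_k$ is $\sO(1)^k$-equivariant.
\end{lemma}

\begin{proof}
Appending a path of surjections to a framing shows that $\pi$ is a fibration on mapping spaces.
The reflections of $U_p$ lift the diagonal sign matrices, and these meet each component of $\mathsf{GL}_k$.
So $\mathsf T_k$ is the fiber.
Given a lift of $A_r$, a lift of $(f,A)$ along the projection $U_{(p,0,\dots,0)}\to U_p$ is a convex choice, since $\Lambda$ does not involve the new coordinates.
So this projection is Cartesian.
Every surjection is standard up to an automorphism of its source.
Finally, allowing negative derivatives and negative diagonal entries in the definition of $j_k$ gives a functor $\bD^k\rtimes\sO(1)^k\to\Tr_n^{\fr}$ over $\Sur_n$.
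\end{proof}

Thus $\RR^k\mapsto\PShv(\mathsf T_k)$ is a functor on $\Sur_n$.
By~\cite[3.2.2.12]{HTT}, $\PShv(\Tr_n^{\fr})$ is the $\infty$-category of sections of the corresponding Cartesian fibration over $\Sur_n^{\op}$.

\subsection{The actions}\label{sec.actions}
We defer the next two lemmas to~\S\ref{sec.free} and~\S\ref{sec.auto}.

\begin{lemma}\label{free}
For each $p\in\NN^k$, the map $\Delta^p\to\mathsf T_k(j_k(-),p)$ is an $\adj$-equivalence.
\end{lemma}

\begin{lemma}\label{auto}
Let $\cG\in\PShv(\mathsf T_k)$.
If $j_k^\ast\cG$ is a $k$-fold Segal space, then its completion has adjoints.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{action}]
Lemma~\ref{free} says that the counit $j_k^\ast j_{k\ast}\cC\to\cC$ is an equivalence for $\cC\in\Cat_k^{\adj}$.
So $j_{k\ast}$ embeds $\Cat_k^{\adj}$ fully faithfully in $\PShv(\mathsf T_k)$.
Suppose that $j_k^\ast\cG\in\Cat_k$.
It has adjoints by Lemma~\ref{auto}.
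Since $j_k^\ast$ is conservative, the unit $\cG\to j_{k\ast}j_k^\ast\cG$ is then an equivalence.
Therefore
\[
\Cat_k^{\adj}\simeq\bigl\{\cG\in\PShv(\mathsf T_k)\mid j_k^\ast\cG\in\Cat_k\bigr\}.
\]
By Lemma~\ref{cart}, sign matrices and standard projections preserve these full subcategories, and act as asserted.
Every morphism of $\Sur_n$ is homotopic to a composite of these.
So the subcategories form a subfunctor.
\end{proof}

\subsection{An adjunction}
We have identified $\Gamma_n$ with a full subcategory of $\PShv(\Tr_n^{\fr})$.
The fiberwise localizations assemble into a left adjoint $L$ to its inclusion, by~\cite[7.3.2.6]{HA}.
Explicitly, $(L\cG)_k$ is the localization of $j_k^\ast\cG$ into $\Cat_k^{\adj}$.
We obtain an adjunction
\begin{equation}\label{adjunction}
Lu^\ast\colon\PShv(\Tr_n)\rightleftarrows\Gamma_n\colon u_\ast .
\end{equation}

For $Y$ open in $U_p$ or in a Thom space, let $y(Y)$ be the presheaf of transversal maps into $Y$, on $\Tr_n$ or on $\Tr_n^{\fr}$.
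For $Y\subset U_p$, let $y^{\fr}(Y)$ be the presheaf on $\Tr_n^{\fr}$ of framed transversal maps into $Y$.
Divide $Q_p$ into unit cubes.
For a subcomplex $K$, let $U_K$ be its open $\frac14$-neighborhood in the sup norm.
For a closed cell $e$, the set $U_e$ is a translate of some $U_q$, and $U_e\subset U_p$ is the image under $j$ of a face map.
We prove the following in~\S\ref{sec.glue}.

\begin{lemma}\label{glue}
\begin{enumerate}
\item[]
\item
For each subcomplex $K\subset Q_p$, the functor $L$ inverts the maps
$\colim_{e\subset K}y(U_e)\to y(U_K)$ and $\colim_{e\subset K}y^{\fr}(U_e)\to y^{\fr}(U_K)$.
\item
Let $p=(1,\dots,1)\in\NN^l$ and $U_\partial=U_{\partial Q_p}$.
Then $L$ carries the following square to a pushout:
\[
\xymatrix{
y^{\fr}(U_\partial)\ar[r]\ar[d]&y^{\fr}(U_p)\ar[d]\\
y(U_\partial)\ar[r]&y(U_p).
}
\]
\end{enumerate}
\end{lemma}

\section{Locality}\label{sec.locality}
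We prove a van Kampen theorem for presheaves on $\bD^n$ that are defined by cutting boxes.
We then put the presheaves of the previous section into that form.

\subsection{The statement}

\begin{definition}
An $n$-dimensional \emph{system} $\cX$ is a topological space $\cP$ of \emph{fields}, together with open subsets
\[
\Omega_0\subset\dots\subset\Omega_n\subset\cP\times\RR^n .
\]
We write $\Omega_j(\phi)$ for the fiber over $\phi\in\cP$.
An open set $V\subset\cP\times\RR^n$ determines the \emph{subsystem} $(\Omega_j\cap V)$, which we also denote by $V$.

A \emph{grid} of size $q\in\NN^n$ consists of real numbers $a^k_0\leq\dots\leq a^k_{q_k}$ for $1\leq k\leq n$.
Its \emph{box} is $\prod_k[a^k_0,a^k_{q_k}]$.
Its \emph{$k$-cuts} are the intersections of the box with the hyperplanes $x_k=a^k_i$.
A grid is \emph{admissible} for $\phi$ if its box lies in $\Omega_n(\phi)$ and each $k$-cut lies in $\Omega_{k-1}(\phi)$.
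The presheaf $Z(\cX)$ on $\bD^n$ assigns to $q$ the space of pairs of a field and an admissible grid of size $q$.
\end{definition}

\begin{observation}\label{fix}
If $q_k=0$, the conditions on the cuts in later directions are vacuous.
Shrinking the box in those directions shows that $Z(\cX)(q_1,\dots,q_{k-1},0,-)$ is essentially constant.

Suppose that fields can be pulled back continuously along products of increasing diffeomorphisms of $\RR$, compatibly with the $\Omega_j$.
Then $Z(\cX)(q)$ is equivalent to the space of fields for which the unit grid on $Q_q$ is admissible.
Indeed, in a compact family one can first separate coincident cuts slightly, and then reparametrize.
\end{observation}

For $r\in\{0,1\}$, write $x'=(x_{r+1},\dots,x_n)$, and let $E'_j$ be the image of $E_j$ in $\RR^{n-r}$.

\begin{definition}
A system is \emph{tame} if, for some $r\in\{0,1\}$, there is a continuous operation $(\phi,\psi)\mapsto\phi\psi$ of the smooth maps $\psi\colon\RR^{n-r}\to\RR^{n-r}$ on fields, with $\phi\,\mathsf{id}=\phi$, satisfying the following.
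\begin{itemize}
\item
Each $\phi$ has a countable set of submersions $g$, from open subsets of $\RR^{n-r}$ to Euclidean spaces, with this property.
If $j\geq r$ and $x\in\Omega_n(\phi\psi)\smallsetminus\Omega_j(\phi\psi)$, then some $g\psi$ vanishes at $x'$, and its derivative there is not surjective on $E'_j$.
\item
If $r=1$, each compact segment in $\Omega_n(\phi)$ parallel to $E_1$ has only finitely many points outside $\Omega_0(\phi)$.
\end{itemize}
\end{definition}

Subsystems of tame systems are tame.

\begin{prop}\label{local}
Let $\cX$ be tame, and let $\{V_\alpha\}$ be an open cover of $\Omega_n$.
Then
\[
\colim_I Z\Bigl(\bigcap_{\alpha\in I}V_\alpha\Bigr)\longrightarrow Z(\cX)
\]
is a Segal equivalence, where $I$ ranges over nonempty finite sets of indices.
\end{prop}

\subsection{Proof of Proposition~\ref{local}}

\begin{lemma}\label{fiberwise}
Let $P$ be a topological space, and let $Z'\subset Z$ be open simplicial subspaces of the product of $P$ with the nerve of the topological poset $\RR$.
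If $Z'_\phi\to Z_\phi$ is a Segal equivalence for each $\phi\in P$, then so is $Z'\to Z$.
\end{lemma}

\begin{proof}
Let $F$ be the colimit-preserving functor from presheaves on $P$ to spaces with $F(U)=\Sing U$.
It inverts stalkwise equivalences~\cite[\S A.3]{HA}.
Put $Z^\sharp_q(U)=\Sing\{a\mid U\times\{a\}\subset Z_q\}$.
By the tube lemma, its stalk at $\phi$ is $\Sing(Z_q)_\phi$.
The natural map $F(Z_q^\sharp)\to\Sing Z_q$ is an equivalence, since it is so for products of open sets and both sides carry open covers to colimits.

Apply the Segal localization to each $Z'^\sharp(U)\to Z^\sharp(U)$.
This commutes with filtered colimits, so the result is a stalkwise equivalence, and $F$ inverts it.
The localization changes $F(Z'^\sharp)$ and $F(Z^\sharp)$ only by colimits of Segal equivalences.
\end{proof}

Call a box $Q\subset\Omega_n(\phi)$ \emph{$0$-good} if $\{\phi\}\times Q$ lies in some $V_\alpha$.
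Call it \emph{$k$-good} if it is divided into $(k-1)$-good boxes by finitely many hyperplanes $x_k=c$, each meeting $Q$ inside $\Omega_{k-1}(\phi)$.
These conditions are open in $(\phi,Q)$, and they pass to smaller boxes.
So they define open subobjects
\[
Z^{(0)}\subset\dots\subset Z^{(n)}\subset Z(\cX).
\]
The $Z(V_\alpha)$ form a levelwise open cover of $Z^{(0)}$, which is therefore the colimit in the proposition.
Two points remain.
\begin{enumerate}
\item Each $Z^{(k-1)}\to Z^{(k)}$ is a Segal equivalence.
\item The inclusion $Z^{(n)}\to Z(\cX)$ is a levelwise equivalence.
\end{enumerate}

\medskip\noindent{\bf Proof of (1).}
By Lemma~\ref{fiberwise}, we may fix the field, and the grid in all directions but the $k$-th.
The two resulting simplicial spaces have the same open set $R\subset\RR$ of vertices.
In each of them, a simplex is a chain $a_0\leq\dots\leq a_q$ in $R$ for which $[a_0,a_q]$ belongs to a family of intervals that is closed under passing to subintervals.

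Prescribe the components $J_0\leq\dots\leq J_q$ of $R$ that contain the vertices.
The space of such simplices is empty or weakly contractible.
If $J_0=J_q$, shrink the chain to a point.
Otherwise, given a compact family, move the vertices in $J_0$ rightward to a common point, those in $J_q$ leftward to a common point, and the others to fixed points.

Each simplicial space is thus equivalent to the simplicial set of chains in $\pi_0R$ whose ends are \emph{linked}, for a reflexive relation that passes to nested pairs.
Every compact interval inside $R$ is $k$-good.
It follows that the relation for $Z^{(k)}$ is the transitive closure of the relation for $Z^{(k-1)}$.

For any such relation on a linearly ordered set, the inclusion into the nerve of its transitive closure is a Segal equivalence.
To see this, reduce by filtered colimits and coproducts to $\{0<\dots<m\}$ with consecutive elements linked.
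Adding the last vertex is a pushout along $\Delta^{\{i,\dots,m-1\}}\to\Delta^{\{i,\dots,m\}}$ for some $i<m$.
So, by induction, the spine maps to both simplicial sets by Segal equivalences.

\medskip\noindent{\bf Proof of (2).}
First, a box $Q\subset\Omega_n(\phi)$ is $n$-good under the following condition.
\begin{itemize}
\item[$(\ast)$]
For each $k$ and each $y\in\RR^{n-k}$, the slice $Q\cap\{x_k=c,\ x_{>k}=y\}$ lies in $\Omega_{k-1}(\phi)$ for a dense set of $c$.
\end{itemize}
We show by induction on $k$ that each $Q\cap\{x_{>k}=y\}$ is $k$-good.
Its slices in direction $k$ are $(k-1)$-good.
By openness and compactness, so are all sufficiently thin slabs, and $(\ast)$ supplies the hyperplanes.

Next, fix $\phi$ and $Q$.
Let $N$ be a convex open neighborhood of $\mathsf{id}$ such that $Q\subset\Omega_n(\phi\psi)$ for all $\psi\in N$.
We claim that the open set of those $\psi\in N$ for which $Q$ is $n$-good is weakly contractible.
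It suffices to show that any smooth family $\psi_z\in N$, for $z\in D^d$, has arbitrarily small perturbations all of whose members satisfy $(\ast)$.

For $k\leq r$ this is part of tameness, so let $k>r$.
Choose distinct rationals $c_1,\dots,c_M$ with $M>d+n$, and submersions $g_1,\dots,g_M$ belonging to $\phi$.
Consider $z$, $y$, points $x'_i$ in the slices determined by $(c_i,y)$, and lines of covectors $\lambda_i$, subject to
\[
g_i\psi_z(x'_i)=0,\qquad\lambda_i\circ d(g_i\psi_z)_{x'_i}\big|_{E'_{k-1}}=0 .
\]
If $g_i$ has $l$ components and $e=\dim E'_{k-1}$, then the index $i$ contributes $e+l-1$ unknowns and $e+l$ equations.
Polynomial maps of sufficiently high degree realize all $1$-jets at $M$ distinct points.
So, by parametric transversality, there are no solutions once a generic small polynomial is added to $\psi_z$.
There are only countably many choices of $k$, $c_i$ and $g_i$.
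For a generic polynomial, each $(z,y)$ therefore excludes fewer than $M$ rationals $c$.
This proves the claim.

Finally, take a family in $Z(\cX)(q)$ over a disk $D$, with $\partial D$ in $Z^{(n)}(q)$.
Choose $N$ so small that its elements keep every grid of the family admissible.
The $n$-good pairs form an open subset of $D\times N$ with weakly contractible fibers over $D$.
A Serre microfibration with weakly contractible fibers is a Serre fibration~\cite[Lemma~2.2]{We}.
So the section $\mathsf{id}$ over $\partial D$ extends over $D$.
The linear homotopy from $\mathsf{id}$ to this section deforms the family into $Z^{(n)}(q)$, relative to $\partial D$.
\qed

\subsection{Transversal maps as fields}
Let $X$ be some $U_p$ or a Thom space, and let $Y\subset X$ be open.
Define a $k$-dimensional system $\cX(Y)$ as follows.
Its fields are all maps $f\colon\RR^k\to X$.
A point $x$ lies in $\Omega_j(f)$ if $f(x)\in Y$, and $\xi\,df_x|_{E_j}\neq0$ for all $\xi\in\Lambda_{f(x)}$.

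For $X=U_p$ there is a framed variant $\cX^{\fr}(Y)$.
Its fields also carry a path $A$ from $df$ to a constant surjection, and the condition at $x$ also requires $\xi A_\tau(x)\neq0$ for all $\tau$.
Smooth maps operate on fields by
\[
(f,A)\psi=\bigl(f\psi,\ (A_\tau\circ\psi)\cdot((1-\tau)d\psi+\tau I)\bigr).
\]
Up to equivalence, only the germ of a field along its box matters.
One sees this by precomposing with maps that fix a neighborhood of the box and have image close to it.

\begin{lemma}\label{collar}
There are equivalences $j_k^\ast y(Y)\simeq Z(\cX(Y))$ and $j_k^\ast y^{\fr}(Y)\simeq Z(\cX^{\fr}(Y))$.
They are natural in $Y$, and they commute with forgetting the framing and with taking its endpoint.
\end{lemma}

\begin{proof}
Let $D(q)\subset Z(\cX^{\fr}(U_q))$ consist of the products of maps with positive derivative, framed by positive diagonal paths ending at $I$, with grids whose entries are mapped to within less than $\frac14$ of $\ZZ$.
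Rounding gives $D(q)\simeq\Delta^q$, naturally in $q$.
Composition then defines a natural map
\[
y^{\fr}(Y)(q)\longrightarrow\Map\bigl(D(q),Z(\cX^{\fr}(Y))\bigr)\simeq Z(\cX^{\fr}(Y))(q),
\]
and likewise without framings.
Identify $\RR^k$ with $U_q$ by a product diffeomorphism that is the identity near $Q_q$.
By Observation~\ref{fix}, our map becomes the inclusion of the space $\mathbf T$ of transversal maps into the space $\mathbf Z$ of fields for which the unit grid is admissible.

Choose a smooth nondecreasing $\sigma\colon\RR\to\RR$ that is constant at $i$ on $[i-\frac13,i+\frac13]$ for each $i\in\ZZ$, and has positive derivative elsewhere.
Choose $\beta\colon\RR\to[0,1]$ equal to $0$ within $\frac14$ of $\ZZ$, and equal to $1$ at distance at least $0.3$ from $\ZZ$.
Define $c\colon U_q\to Q_q$ by
\[
c_i(x)=\sigma(x_i)\prod_{i'<i}\beta(x_{i'}).
\]
Join $c$ to the identity by first deforming $\beta$ linearly to $1$, and then $\sigma$ linearly to the identity.
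For a map $e$ in this homotopy, let $e^\ast(f,A)$ be $fe$, framed by $df\cdot((1-\tau)de+\tau I)$ followed by $A\circ e$.

Given $x$, let $m$ be the least index with $\sigma(x_m)\in\ZZ$, or $k+1$ if there is none.
During the first stage, $e(x)$ lies in $Q_q$, and on an $m$-cut if $m\leq k$.
Also $e_i=\sigma(x_i)$ near $x$ for $i\leq m$, and $de_x$ is positive diagonal on $E_{m-1}$.
Moreover $\ell(e(x))\leq m-1\leq\ell(x)$.
So $e^\ast$ preserves both $\mathbf T$ and $\mathbf Z$.
The same holds during the second stage, where $e$ is a product of increasing transversal maps that preserve the unit grid.

Near $x$, the map $c$ depends only on $x_1,\dots,x_{\ell(x)}$.
So $c^\ast$ carries $\mathbf Z$ into $\mathbf T$, and it is a homotopy inverse to the inclusion.
\end{proof}

For Thom spaces these systems are tame, using local fiber coordinates for the submersions.
For $X=U_p$ we pass to the \emph{thin} systems.
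These have the same definition, except that $\ell(x)$ is replaced by the largest $l$ with $x_1,\dots,x_l\in\frac12+\ZZ$.
Their conditions are thus imposed only along the sets
\[
W_l=\bigl\{x\mid f_1(x),\dots,f_l(x)\in\tfrac12+\ZZ\bigr\}.
\]
The thin systems are tame with $r=0$, using translates of the maps $(f_1,\dots,f_l)$.

\begin{observation}\label{stretch}
Let $g_\lambda$ be the flow of $-\sum_i\sin(2\pi x_i)\partial_i$, for $\lambda\geq0$.
It operates on fields by \emph{stretching}:
\[
(f,A)\mapsto\bigl(g_\lambda f,\ ((1-\tau)dg_\lambda+\tau I)A_\tau\bigr).
\]
Stretching preserves the thin conditions, the original conditions, and each condition $f(x)\in U_K$.
For large $\lambda$, it carries any compact family satisfying the thin conditions into one satisfying the original conditions.
So if a thin subsystem $V$ is preserved by stretching, then $Z(V)$ is equivalent to its subspace on which the original conditions hold.
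\end{observation}

\section{Adjoints}
We prove Lemmas~\ref{free} and~\ref{auto}, writing $n$ for $k$.
Points of $\RR^n$ are written $(t,b)$ with $t=x_1$, and lines parallel to $E_1$ are called \emph{vertical}.
A map of systems is called an $\adj$-equivalence if it induces one on $Z$.

\subsection{Walls}
Let $\cW$ be the system whose fields are the smooth functions $h\colon\RR^n\to\RR$, with
\[
\Omega_j=\{h\neq0\text{ or }dh|_{E_j}\neq0\}.
\]
It is tame.
A \emph{fold} is a point where $h=\partial_th=0$.
An \emph{orthant} $O$ is a set of covectors defined by prescribing the strict signs of one or more of the coordinates $\xi_i$.
It is \emph{horizontal} if it does not prescribe the sign of $\xi_1$.
Let $\cW^O$ be the subsystem in which $dh\in O$ at zeros of $h$.
For horizontal $O$, let $\cW^{[O]}$ be the subsystem in which $dh\in O$ at folds.

\begin{lemma}\label{planar}
\begin{enumerate}
\item[]
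\item If $O$ is not horizontal, the signs of $h$ on the $1$-cuts give $Z(\cW^O)\simeq\square^1$.
\item There is an equivalence $Z(\cW^{\xi_2>0})\simeq\Adj$, under which the subsystems with $\xi_1>0$ and with $\xi_1<0$ give the two generating $1$-morphisms.
\end{enumerate}
\end{lemma}

\begin{proof}
Use the unit grid.
In both cases, once the cooriented zero set and the signs of its complementary regions are given, $h$ is a convex choice.

In (1), fix the signs on the $1$-cuts.
The zero set is then empty, or it is a graph $t=g(b)$ between two prescribed cuts, with prescribed signs for some derivatives of $g$.
These graphs form a nonempty convex set.

In (2), write $y=(x_3,\dots,x_n)$.
The zeros on each $2$-cut are graphs $t=z(y)$.
Each line in the $x_2$ direction contains at most one zero.
So all of these functions $z$, together with the $1$-cuts, are strictly ordered, independently of $y$.
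Fix this order and the signs.
The functions $z$ then range over a nonempty convex set.
Given them, the zero set is a graph $x_2=g(t,y)$.
For each $2$-cut $x_2=i$, the sign of $g-i$ is prescribed everywhere, and the sign of $\partial_tg$ is prescribed where $g=i$.
This is again a convex choice.
So $Z(\cW^{\xi_2>0})$ is levelwise discrete.

Record the components of $\{h>0\}$ on each vertical edge of the grid, and the maps induced by increasing $x_2$.
This identifies the components of $Z(\cW^{\xi_2>0})$ with the nerve of the following $2$-category.
Its objects are $+$ and $-$, and its $1$-morphisms are alternating words.
Its $2$-morphisms are the monotone maps between the sets of letters $+$ that preserve an initial $+$ and a final $+$, when present.
This is the description of $\Adj$ in~\cite{SS}, with generators $-+$ and $+-$.
\end{proof}

\begin{prop}\label{walls}
For orthants $O\subset O'$, the map $\cW^O\to\cW^{O'}$ is an $\adj$-equivalence.
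\end{prop}

The inductive step rests on the following lemma, which we prove in~\S\ref{sec.folds}.

\begin{lemma}\label{folds}
Assume Proposition~\ref{walls} in dimension $n-1$.
Then, for horizontal orthants $O\subset O'$, the map $\cW^{[O]}\to\cW^{[O']}$ is an $\adj$-equivalence.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{walls}]
There is nothing to prove for $n=1$.
Let $n\geq2$, and write $\cW^\pm=\cW^{\pm\xi_1>0}$.
For horizontal $O$, cover $\cW^{[O]}$ by $\cW^O$, $\cW^+$ and $\cW^-$, and compare with the induced cover of $\cW^O$.
By Proposition~\ref{local} and Lemma~\ref{planar}(1), the map $\cW^O\to\cW^{[O]}$ is an $\adj$-equivalence.

We claim that both maps $\cW^\pm\to\cW^{[O]}$ are $\adj$-equivalences.
For $O=\{\xi_2>0\}$, this follows from the previous paragraph, Lemma~\ref{planar} and~(B).
Replacing $h$ by $-h$ gives the case $O=\{\xi_2<0\}$.
Every horizontal orthant meets one of these two, so Lemma~\ref{folds} gives the general case.

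By two-out-of-three and Lemma~\ref{planar}(1), the proposition now holds whenever the smaller orthant is not horizontal.
Every orthant contains one that is not horizontal, so it holds always.
\end{proof}

\subsection{Proof of Lemma~\ref{folds}}\label{sec.folds}
All the systems below depend on $O$.
We call such a system \emph{insensitive} if enlarging $O$ to $O'$ induces an $\adj$-equivalence.

\medskip\noindent{\bf Step 1: bounding the order of folds.}
Let $\cW_m\subset\cW^{[O]}$ be the subsystem in which $h,\partial_th,\dots,\partial_t^{m+1}h$ have no common zero.
Adding a generic small polynomial in $t$ moves any compact smooth family into some $\cW_m$.
So $Z(\cW^{[O]})\simeq\colim_mZ(\cW_m)$.
The system $\cW_0$ does not depend on $O$.
Fix $m\geq1$ and assume that $\cW_{m-1}$ is insensitive.
We show that $\cW_m$ is insensitive.

\medskip\noindent{\bf Step 2: flattening the worst folds.}
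Put
\[
v=(\partial_th,\dots,\partial_t^{m-1}h),\qquad H=\{\partial_t^mh=0\},\qquad\Sigma=H\cap\{h=0,\ v=0\}.
\]
Define a system $\widetilde\cW_m$.
Its fields are the triples $(h,\rho,w)$ of smooth maps to $\RR$, $\RR_{\geq0}$ and $\RR^{m-1}$ such that
\[
\rho v=0\quad\text{and}\quad\langle w,v\rangle\geq0\qquad\text{everywhere on }H.
\]
Its conditions are those of $\cW_m$, together with the condition that $\rho>0$ or $w\neq0$ at points of $\Sigma$.

This system is tame with $r=1$.
Indeed, each fold lies on a hypersurface $\{\partial_t^ih=0,\ \partial_t^{i+1}h\neq0\}$, which is locally a graph over the coordinates $b$.
The restriction of $h$ to this graph has derivative $d_bh$ at folds.
These restrictions supply the required submersions.

We claim that $Z(\widetilde\cW_m)\to Z(\cW_m)$ is a levelwise equivalence.
Take a family in $Z(\cW_m)(q)$ over a disk, with a lift $(\rho,w)$ over the boundary.
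Let $C$ be the compact set of pairs of a member of the family and a point of $\Sigma$ in its box.
Near $C$ we have $\partial_t^{m+1}h\neq0$.
So each $x$ near $C$ has a unique nearby point $\bar x\in H$ on its vertical line.
Put $s(x)=t(x)-t(\bar x)$.
Choose cutoff functions $\chi$ and $\chi'$, supported near $C$ and equal to $1$ near $C$, with $\chi=1$ near the support of $\chi'$.
For an $\RR^{m-1}$-valued function $\omega$ on $H$, put
\[
\Pi[\omega](x)=\chi(x)\sum_{i=1}^{m-1}\omega_i(\bar x)\,\frac{s(x)^i}{i!}.
\]
Near the support of $\chi'$, adding $\Pi[\omega]$ to $h$ leaves $H$ unchanged and adds $\omega$ to $v|_H$.

Let $\theta$ be a bump function on $\RR^{m-1}$ that equals $1$ near $0$, and take $\omega=-\theta(v/\epsilon)v$.
Then $\omega=O(\epsilon)$, and $d\omega$ is bounded independently of $\epsilon$.
So $\Pi[\omega]$ and its $t$-derivatives are $O(\epsilon)$.
Its first $b$-derivatives are bounded by $O(\epsilon)+\kappa\sup_{\operatorname{supp}\chi}|s|$, with $\kappa$ independent of $\chi$ and $\epsilon$.
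Choose first $\chi$ with small support, then $\chi'$, and then $\epsilon$ small.
The homotopy $h_\lambda=h+\lambda\Pi[\omega]$ then stays in $Z(\cW_m)$, and its points of $\Sigma$ in the box stay as close to $C$ as we please.

Let $\theta'$ be a bump function that is positive at $0$ and supported where $\theta=1$.
With $v$ still referring to $h$, the field $h_1$ has the lift
\[
\rho_1=\chi'\,\theta'(v(\bar x)/\epsilon),\qquad w_1=\chi'\,v(\bar x).
\]
Over the boundary, the linear homotopies
\[
(h,\rho,w)\rightsquigarrow(h,\chi'\rho,\chi'w)\rightsquigarrow(h_1,\chi'\rho,\chi'w)\rightsquigarrow(h_1,\rho_1,w_1)
\]
stay in $Z(\widetilde\cW_m)$.
For the second, note that $v|_H$ is only multiplied by a nonnegative function on the support of $\chi'$.
For the third, note that $\langle w_1,v\rangle>0$ at those points of $H$ near $C$ where $\rho_1=0$.
This proves the claim.

\medskip\noindent{\bf Step 3: a cover.}
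Let $\cA\subset\widetilde\cW_m$ be the subsystem in which $w\neq0$ at points of $\Sigma$.
Let $\cA_0\subset\cA$ be the complement of $\Sigma$.
Since $(\rho,w)$ is a convex choice, $Z(\cA_0)\simeq Z(\cW_{m-1})$.

Given a compact family in $Z(\cA)$, choose $\chi$ and $\chi'$ as before, and deform $(\rho,w)$ linearly to $(0,\chi'w)$.
Then deform $h$ to $h+\delta\,\Pi[w|_H]$ for small $\delta>0$.
On $H$ near $C$, the new value $v+\delta w$ of $v$ pairs positively with $w$.
So $\Sigma$ leaves the box.
Members of $Z(\cA_0)$ remain in $Z(\cA_0)$ throughout.
Thus $Z(\cA_0)\simeq Z(\cA)$, and $\cA$ is insensitive.

Now put
\[
V=\{\rho>0\}\cap\{\partial_t^{m+1}h\neq0\}\cap\{\partial_th\neq0\text{ or }\partial_t^mh=0\}.
\]
This set is open.
Indeed, near a point of $V\cap H$, and for all nearby fields, $v$ vanishes on $H$, so Taylor's theorem shows that $\partial_th$ vanishes only on $H$.
A vertical segment in $V$ contains at most one critical point of $h$, and that point is a simple zero of $\partial_t^mh$.

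The subsystems $\cA$ and $V$ cover $\widetilde\cW_m$.
Their intersection is covered by $V\cap\{w\neq0\}$ and by a subsystem without folds.
Subsystems without folds do not depend on $O$.
By Proposition~\ref{local}, it remains to show that $V$ and $V\cap\{w\neq0\}$ are insensitive.
Let $\cM$ denote either one.

\medskip\noindent{\bf Step 4: reduction to dimension $n-1$.}
By Observation~\ref{levelwise}, we may fix $q_1$.
Then $Z(\cM)(q_1,-)$ is the presheaf of a tame $(n-1)$-dimensional system.
Its fields are the fields of $\cM$ together with numbers $a_0\leq\dots\leq a_{q_1}$.
Its conditions at $b$ are those of $\cM$ along the segment $[a_0,a_{q_1}]\times\{b\}$, including $h(a_i,b)\neq0$.

Let $N_0$ be the open set on which this segment lies in $V$ (respectively in $V\cap\{w\neq0\}$) and contains a critical point different from each $a_i$.
Regard $N_0$ as a system with all $\Omega_j$ equal.
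On $N_0$, let $g(b)$ be the critical value, and put
\[
\gamma(b)=\min_i|h(a_i,b)-g(b)|>0 .
\]
The function $g$ is smooth, its zeros are the folds, and $dg=d_bh$ at the critical point.
Both $N_0$ and $\gamma$ are unchanged when a function of $b$ is added to $h$.

Our $(n-1)$-dimensional system is covered by a subsystem without folds, and by the subsystem $N$ defined by $N_0$ and $|g|<\gamma$.
By Proposition~\ref{local}, it suffices to treat $N$.
On $N$, the remaining conditions say exactly that $g$ satisfies the conditions of the $(n-1)$-dimensional wall system for $O$, which we denote by $\bar\cW^O$.

A global function $\hat g$ having the same $1$-jet as $g$ along the box is a convex choice.
So $Z(N)$ is equivalent to a subspace of
\begin{equation}\label{product}
Z(N_0)\underset{\text{grids}}\times Z(\bar\cW^O).
\end{equation}
Given a compact family $(h,\hat g)$ in~\eqref{product}, extend $g$ from the box to a global $\tilde g$.
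For small $\epsilon>0$, the homotopy
\[
\bigl(h+\lambda(\epsilon\hat g-\tilde g),\ (1-\lambda+\lambda\epsilon)\hat g\bigr),\qquad0\leq\lambda\leq1,
\]
preserves that subspace and ends in it.
So $Z(N)$ is equivalent to~\eqref{product}.

Reparametrizing the second factor as in Observation~\ref{fix} shows that~\eqref{product} is equivalent to $Z(N_0)\times Z(\bar\cW^O)$.
Shrinking boxes shows that $Z(N_0)$ is essentially constant, and it does not depend on $O$.
These equivalences are natural in $O$.
By hypothesis $\bar\cW^O$ is insensitive, so $N$ is insensitive.
\qed

\subsection{Compression}\label{sec.compress}
Fix $p\in\NN^n$.
Let $\cX_p$ be the thin framed system for $U_p$, restricted to the fields with $A_1=I$.
Explicitly, $x\in\Omega_j$ means the following: whenever $x\in W_l$, the first $l$ rows of $df_x|_{E_j}$ are independent, as are the first $l$ rows of each $A_\tau(x)$.
Write $\eta_\tau$ for the first row of $A_\tau$.
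It is a path of covectors from $df_1$ to $dx_1$.

A field is \emph{compressed} at $x$ if the first coordinate of $\eta_\tau(x)$ is positive for all $\tau$.
Let
\[
\cX_p^+\subset\cX_p^c\subset\cX_p
\]
be the subsystems in which fields are compressed along $W_1$, and along $W_2$, respectively.

Let $\cX$ be $\cX_p$ or $\cX_p^c$.
For a subcomplex $K\subset Q_q$, let $\FF(K)$ be the Kan complex of families of germs along $K$ of fields that satisfy, on $K$, the admissibility conditions of the unit grid.
Cutting off shows that passage to germs is a trivial fibration.
So $\FF(Q_q)\simeq Z(\cX)(q)$, by Observation~\ref{fix}.

\begin{lemma}\label{segal}
For each cell $e$, the map $\FF(e)\to\FF(\partial e)$ is a Kan fibration.
Consequently $Z(\cX)$ is an $n$-fold Segal space, and $Z(\cX)(\partial\square^j)\simeq\FF(\partial[0,1]^j)$.
\end{lemma}

\begin{proof}
Let $\phi_\lambda$ be a homotopy of compact families that is admissible on $\partial e$, with $\phi_0$ admissible on $e$.
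By compactness there is a $\delta>0$ such that all fields close to some $\phi_\lambda$ have two properties.
They are admissible on the $\delta$-collar of $\partial e$.
At points of $W_l$ within $\delta$ of a facet $x_k=\text{const}$, the first $l$ rows of $A_\tau|_{E_{k-1}}$ are independent for $\tau\leq\delta$.

Take a fine subdivision $0=\lambda_0<\dots<\lambda_M=1$.
Take cutoffs of the form $\chi_i=1-\prod_k(1-\chi_{ik}(x_k))$, with $k$ running over the directions of $e$.
Here $\chi_{ik}$ equals $1$ near the ends of the $k$-th interval of $e$ and is supported within $\delta$ of them, and $\chi_i=1$ on the support of $\chi_{i+1}$.
Put
\[
(f',A')=\phi_0+\sum_i\chi_i\cdot\bigl(\phi_{\min(\lambda,\lambda_i)}-\phi_{\min(\lambda,\lambda_{i-1})}\bigr).
\]
At each point, this is a convex combination of two nearby fields of the homotopy.

The discrepancy $df'-A'_0$ at $x$ vanishes on $E_{k-1}$, where $k$ is the least direction in which $x$ is within $\delta$ of a facet.
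Add this discrepancy to $A'_\tau$, multiplied by a function of $\tau$ that equals $1$ at $0$ and is supported in $[0,\delta]$.
The result is a field.
It satisfies the rank conditions, since these can be checked on $E_{k-1}$ or on a subspace of it.
It satisfies the compression condition, since $k\geq2$ at points of $W_1$.
So we have the required lift.

The remaining assertions follow from Observation~\ref{fix} and the fact that $\FF$ carries unions to fiber products.
\end{proof}

We use the following consequence of holonomic approximation.

\begin{theorem}[{\cite[4.4.1]{EM1}, \cite[\S2.2]{EM2}}]\label{EM}
Let $M\subset\RR^j$ be a cooriented hypersurface, and let $K\subset M$ be a compact polyhedron of positive codimension.
Let $G_\sigma\colon M\to S^{j-1}$ be a homotopy that starts at the Gauss map.
Then there is a $C^0$-small isotopy of $M$ whose Gauss map at each time $\sigma$ is arbitrarily close to $G_\sigma$ near $K$.
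The same holds for smooth compact families.
The isotopy can be taken constant near closed subsets of $K$, and of the parameter space, near which $G_\sigma$ is constant.
\end{theorem}

\begin{lemma}\label{compress}
The map $Z(\cX_p^c)\to Z(\cX_p)$ is dense.
\end{lemma}

\begin{proof}
Let $Q=[0,1]^j\times\{0\}$.
Take a family over $D^d$ of fields that are admissible on $Q$ and compressed along $W_2\cap\partial Q$, and whose members over $\partial D^d$ are compressed along $W_2\cap Q$.
Here $d=0$ if $j<n$.
By Lemma~\ref{segal}, we must deform it, through such families, until all its members are compressed along $W_2\cap Q$.
We may assume that the family is smooth.
We may also assume that $j\geq2$, since otherwise $W_2\cap Q$ is empty.
By admissibility, $K=W_2\cap Q$ is a family of compact $(j-2)$-manifolds with corners, transverse to the faces of $Q$.

We first arrange that $\eta_\tau|_{E_j}\neq0$ along $K$.
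For $j=n$ this is given.
For $j<n$ it holds near the boundary of $K\times[0,1]$.
That manifold has dimension $j-1$, so a small perturbation of $A$ achieves it everywhere.

Choose a function $\lambda$ on $D^d\times Q$, with values in $[0,1]$, that vanishes near the boundary and is such that the fields are compressed along $K$ on the closure of $\{\lambda<1\}$.
Apply Theorem~\ref{EM} to a neighborhood of $K$ in $W_1\cap Q$, with $G_\sigma(x)$ the direction of $\eta_{\sigma\lambda(x)}(x)|_{E_j}$.
Extend the resulting isotopy from a neighborhood of $K$ to an ambient isotopy $\psi_\sigma$ of $\RR^j$ supported in the interior of the cube, and take its product with the identity of $\RR^{n-j}$.
Put $f^\sigma=f\psi_\sigma^{-1}$, with framing
\[
A^\sigma_\tau(\psi_\sigma x)=A_\tau(x)\,\bigl(d\psi_{(1-\tau)\sigma}\bigr)_x^{-1}.
\]

We now correct the first row of this framing along $K$.
For $x\in K$, put
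\[
\eta^\sigma_\tau(x)=\eta_{\sigma\lambda+(1-\sigma\lambda)\tau}(x)+\kappa(\tau)\Bigl((df^\sigma_1)_{\psi_\sigma x}-\eta_{\sigma\lambda}(x)\Bigr),
\]
where the cutoff $\kappa$ equals $1$ at $0$ and has very small support.
This is a path from $df_1^\sigma$ to $dx_1$.
It does not vanish, because the restrictions of $df_1^\sigma$ and $\eta_{\sigma\lambda}$ to $E_j$ have nearly the same direction.
For $\sigma=1$ its first coordinate is positive, because at each point either $\lambda=1$ or the original field is compressed.

The covector $\eta^\sigma_\tau$ agrees with the first row of $A^\sigma_\tau$ when $\sigma=0$, when $\tau\in\{0,1\}$, and near the boundary of $D^d\times Q$.
The group $\mathsf{GL}_n$ acts transitively on nonzero covectors.
So homotopy lifting gives a $\mathsf{GL}_n$-valued function, equal to $I$ on these loci, which carries the latter row to the former by right multiplication.
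Extend it from $\psi_\sigma K$ to $\RR^n$ by homotopy extension in $\sigma$.
Multiplying $A^\sigma$ by it preserves every rank condition, and gives the required deformation.
\end{proof}

\subsection{Proof of Lemma~\ref{free}}\label{sec.free}
We use induction on $n$, the case $n=0$ being trivial.
By Lemma~\ref{collar} and Observation~\ref{stretch}, the map in question is the composite
\[
\Delta^p\simeq D(p)\longrightarrow Z(\cX_p^+)\longrightarrow Z(\cX_p^c)\longrightarrow Z(\cX_p).
\]
The last map is an $\adj$-equivalence by Lemma~\ref{compress} and~(A).
We treat the other two.

\medskip\noindent{\bf The middle map.}
For $n=1$ it is the identity, so let $n\geq2$.
The system $\cX_p^c$ is covered by $\cX_p^+$ and by finitely many disjoint subsystems $\cN$.
Each $\cN$ is defined by requiring $f_1$ to lie between two given consecutive integers in $[0,p_1]$, and $f_2$ to lie in a given component of the complement of $\frac12+\ZZ$ in $U_{p_2}$.
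By Proposition~\ref{local}, it suffices to show that $\cN\cap\cX_p^+\to\cN$ is an $\adj$-equivalence.

Let $P$ be the contractible space of paths of nonzero covectors that end at $dx_1$.
Call a subset $C\subset P$ \emph{basic} if it is defined by subdividing $[0,1]$ into closed intervals and requiring each to map into a given orthant.
Basic sets are open and convex, they cover $P$, and their finite intersections are basic or empty.
Let $\cN^C\subset\cN$ be the subsystem in which $\eta\in C$ along $W_1$.
Then $\cN\cap\cX_p^+=\cN^{C_+}$, where $C_+$ consists of the paths in $\{\xi_1>0\}$.

Let $C$ be nonempty, with first orthant $O(C)$.
Identifying the range of $f_1$ with $\RR$ turns $f_1$ into a field of $\cW^{O(C)}$.
All the remaining data are a convex choice.
So
\begin{equation}\label{basic}
Z(\cN^C)\simeq Z(\cW^{O(C)}).
\end{equation}
By Proposition~\ref{walls}, every inclusion of nonempty basic sets induces an $\adj$-equivalence.

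By Proposition~\ref{local}, $Z(\cN)$ is Segal equivalent to the colimit of the $Z(\cN^C)$ over the finite intersections $C$ of basic sets.
This colimit may be computed under $Z(\cN^\emptyset)$, and then the empty intersections may be omitted.
The remaining indexing poset is the nerve of a good cover of $P$, so it is weakly contractible.
Hence each $\cN^C\to\cN$ with $C\neq\emptyset$ is an $\adj$-equivalence.

\medskip\noindent{\bf The first map.}
Write $p=(p_1,p')$ and $Z'=Z(\cX_{p'})$.
Taking products of fields factors the first map as
\[
D(p_1)\boxtimes D(p')\longrightarrow D(p_1)\boxtimes Z'\longrightarrow Z(\cX_p^+).
\]
The left map is an $\adj$-equivalence, by induction and Observation~\ref{levelwise}.
For the right map, cover the range of $f_1$ by the sets $U_e$.
By Proposition~\ref{local} for the target, and the spine of $\Delta^{p_1}$ for the source, we may assume that $p_1\leq1$.

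Since $\partial_tf_1>0$ along $W_1$, the values of $f_1$ on the $1$-cuts determine a monotone map $\alpha\colon[q_1]\to[p_1]$.
If $\alpha$ is constant, the box misses $W_1$, and the corresponding part of $Z(\cX_p^+)(q_1,-)$ is contractible.

Suppose that $\alpha$ is not constant.
Then $W_1$ is a graph over the remaining coordinates of the box.
Write $A_\tau$ in blocks according to $\RR^n=\RR\times\RR^{n-1}$.
Along the graph, restrict $(f_2,\dots,f_n)$, and form the Schur complement $A_{22}-A_{21}A_{11}^{-1}A_{12}$.
This is a germ of a field of $\cX_{p'}$, and the rank conditions correspond exactly.
Conversely, given such a germ, the following are successive convex choices:
\begin{itemize}
\item the graph, and then $f_1$;
\item the extension of $(f_2,\dots,f_n)$ off the graph;
\item the first row and column of $A$ along the graph;
\item the extension of $A$ off the graph.
\end{itemize}
So the right map is an equivalence on this part.

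The right map is therefore a pushout of copies of $\Delta^0\boxtimes Z'\to\ast$.
This is an $\adj$-equivalence, because $Z'$ is $\adj$-equivalent to $\Delta^{p'}$ and $\cC(0,-)$ is essentially constant for each $\cC\in\Cat_n$.
\qed

\subsection{Proof of Lemma~\ref{auto}}\label{sec.auto}
We use induction on $n$; there is nothing to prove for $n\leq1$.
Let $Z=j_n^\ast\cG$.
Restrict $\cG$ along the functor $\mathsf T_{n-1}\to\mathsf T_n$ given by product with $U_1$.
By induction, the completion of $Z(1,-)$ has adjoints.
Hence so do its fibers over the space $Z(0)^2$, and these are the hom-categories of $\widehat Z$.

By~(A), each $1$-morphism of $\widehat Z$ comes from a point of $\cG(p)$, where $p=(1,0,\dots,0)$.
By the Yoneda lemma, it is the image of the generating cell under a map $Z(\cX_p)\to\widehat Z$.
Let $C^\pm\subset P$ consist of the paths that lie in $\{\pm\xi_2>0\}$ on $[0,\frac12]$ and in $\{\xi_1>0\}$ on $[\frac12,1]$.
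Both sets meet $C_+$.
By~\eqref{basic} and Lemma~\ref{planar}, the generating cell factors through $Z(\cN^{C^\pm})\simeq\Adj$.
For $C^+$ it is the generator $-+$.
For $C^-$, after replacing $h$ by $-h$, it is the generator $+-$.
So the $1$-morphism has both adjoints.
\qed

\section{Using locality to prove the main results}

\subsection{Proof of Lemma~\ref{glue}}\label{sec.glue}
Since $L$ is computed fiberwise, it suffices to prove both assertions up to Segal equivalence after applying each $j_k^\ast$.
By Lemma~\ref{collar} and Observation~\ref{stretch}, we may work with the thin $k$-dimensional systems.
Part~(1) is then Proposition~\ref{local} for the cover by the conditions $f(x)\in U_e$, because $U_e\cap U_{e'}=U_{e\cap e'}$.

For~(2), let $V_\partial$ and $V_\partial^{\fr}$ be the subsystems in which $f(x)\in U_\partial$.
Let $V$ be the unframed subsystem in which $df_x$ is surjective.
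Let $V^{\fr}$ be the framed subsystem in which every $A_\tau(x)$ is surjective.
Stretching preserves all four.

The complement of $U_\partial$ is the set where $\Lambda$ consists of all nonzero covectors.
So the original conditions at $x$ imply that $x$ lies in $V_\partial\cup V$, respectively in $V_\partial^{\fr}\cup V^{\fr}$.
By Observation~\ref{stretch} and Proposition~\ref{local}, there is a Segal equivalence
\[
Z(V_\partial)\underset{Z(V_\partial\cap V)}\amalg Z(V)\longrightarrow j_k^\ast y(U_p),
\]
and likewise with framings.
Since a box is contractible, so is the space of homotopies over it, through surjections, from $df$ to a constant surjection.
So forgetting the framing gives equivalences $Z(V^{\fr})\simeq Z(V)$ and $Z(V_\partial^{\fr}\cap V^{\fr})\simeq Z(V_\partial\cap V)$.
Part~(2) follows by pasting pushouts.
\qed

\subsection{Proof of Theorem~\ref{main1}}\label{sec.main1}
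For $\cG\in\PShv(\Tr_n)$, write $\cG_{|k}$ for the restriction of $j^\ast\cG$ to $\bD^k$.
It agrees with $j_k^\ast u^\ast\cG$.
We show that~\eqref{adjunction} restricts to an adjoint equivalence.

\medskip\noindent{\bf The right adjoint.}
For $\cC\in\Gamma_n$ we have $u_\ast\cC(p)=\Map(y(U_p),\cC)$.
By Lemma~\ref{glue}(1) with $K=Q_p$, this is Segal in each variable.
The constancy condition holds for every presheaf on $\Tr_n$.
So $u_\ast\cC$ is a Segal sheaf.
The presheaves $y^{\fr}(U_e)$ are representable, so Lemma~\ref{glue} also gives, for each $l\leq n$, a pullback square
\begin{equation}\label{cells}
\vcenter{\xymatrix{
u_\ast\cC(\square^l)\ar[r]\ar[d]&\cC_l(\square^l)\ar[d]\\
u_\ast\cC(\partial\square^l)\ar[r]&\cC_l(\partial\square^l).
}}
\end{equation}
Its horizontal maps come from the counit.

\medskip\noindent{\bf The left adjoint.}
Let $\cG$ be a Segal sheaf, and put $\cC=Lu^\ast\cG$.
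By Lemma~\ref{auto}, the completion of $\cG_{|k}$ already has adjoints, so it is $\cC_k$.
Let $j\leq k\leq l$.
By~(A), a map $\partial\square^j\to\cC_k$ lifts to $\cG$, one face at a time.
Again by~(A), a filler for it in $\cC_l$ then lifts to $\cG$ as well.
So $\cC$ is a flagged dagger $(\infty,n)$-category.

\medskip\noindent{\bf The unit.}
With the same notation, (A) says that $\cG(\square^l)$ is the pullback of $\cG(\partial\square^l)$ and $\cC_l(\square^l)$ over $\cC_l(\partial\square^l)$.
Comparing with~\eqref{cells}, induction on $l$ shows that $\cG\to u_\ast\cC$ is an equivalence on each $\square^l$.
Both are Segal sheaves, so the unit is an equivalence.

\medskip\noindent{\bf The counit.}
Let $\cC\in\fCat_n^\dagger$.
By~\eqref{cells}, the map $(u_\ast\cC)_{|k}\to\cC_k$ is an equivalence on $k$-morphisms with given boundary.
For $j<k$, its restriction to $\bD^j$ is the composite
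\[
(u_\ast\cC)_{|j}\longrightarrow\cC_j\longrightarrow(\cC_k)_{\leq j}.
\]
The first map is $j$-surjective by~\eqref{cells}, and the second by Definition~\ref{def.dagger}.
So $(u_\ast\cC)_{|k}\to\cC_k$ is dense.
By~(A), the counit is an equivalence.
\qed

\subsection{Proof of Theorem~\ref{main2}}\label{sec.main2}
Call a map of presheaves on $\Tr_N$ \emph{local} if every Segal sheaf inverts it.
By Theorem~\ref{main1}, every Segal sheaf has the form $u_\ast\cC$.
So a map is local if its restriction to $\bD^i$ is a Segal equivalence for each $i\leq N$.

\medskip\noindent{\bf Framed tangles.}
Let $p=(1,\dots,1)\in\NN^k$.
Regard $U_p$ as an open subset of $S=\Th(\RR^k)$, with its center $c$ at the origin.
Transversal maps to $U_p$ are then transversal maps to $S$.
We claim that
\begin{equation}\label{sphere}
\vcenter{\xymatrix{
y(U_\partial)\ar[r]\ar[d]&y(U_p)\ar[d]\\
y(S\smallsetminus c)\ar[r]&y(S)
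}}
\end{equation}
is a pushout up to a local map.

Fix a dimension $i\leq N$.
Let $\cM$ be the tame system whose fields are pairs of a map $f\colon\RR^i\to S$ and a continuous function $s\colon\RR^i\to\RR$.
We put $x\in\Omega_j$ if the following hold:
\begin{itemize}
\item $x\in\Omega_j(f)$ in the system $\cX(S)$;
\item if $f(x)=c$, then $s(x)<0$;
\item if $s(x)\leq1$, then $f(x)\in U_p$ and $x\in\Omega_j(f)$ in the thin system for $U_p$.
\end{itemize}
Cover $\cM$ by $\{s<1\}$ and $\{s>0\}$.
By Proposition~\ref{local}, this gives a pushout square up to Segal equivalence.

At points of $f^{-1}(c)$, the first condition implies the conclusion of the third.
So, in each corner of this square, $s$ is a convex choice.
Forgetting $s$ identifies $\cM$ with $\cX(S)$, and $\{s>0\}$ with $\cX(S\smallsetminus c)$.
It identifies $\{s<1\}$ and $\{0<s<1\}$ with the thin systems for $U_p$ and for $U_p\smallsetminus c$.
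Stretching carries compact subsets of $U_p\smallsetminus c$ into $U_\partial$.
By Observation~\ref{stretch} and Lemma~\ref{collar}, the square is therefore the restriction of~\eqref{sphere} to $\bD^i$.
This proves the claim.

There are no transversality conditions on $S\smallsetminus c$, so $y(S\smallsetminus c)\simeq\ast$.
By Lemma~\ref{glue}(1), the space $\Map_\ast(\Tang_N^{\RR^k},\cG)$ is thus the fiber of $\cG(\square^k)\to\cG(\partial\square^k)$ over the base point.
This fiber is $(\Omega^k\cG)(0)$.
The identification is evaluation on the cell $U_p\to S$, which is a single positively framed point.

\medskip\noindent{\bf Other structures.}
Let $\nu$ be a bundle over a manifold $B$.
For open $B'\subset B$, let $Y(B')\subset\Th(\nu)$ be the complement of the zero section over $B\smallsetminus B'$.
Consider the radial expansion of $\Th(\nu)$ that sends $v$ to $v/(1-\lambda|v|^2)$ if $\lambda|v|^2<1$, and to $\infty$ otherwise.
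It preserves transversality.
For large $\lambda$, it carries any compact subset of $Y(B')$ into $\Th(\nu|_{B'})$.
So $y(Y(B'))\simeq\Tang_N^{\nu|_{B'}}$, by Lemma~\ref{collar}.

By Proposition~\ref{local}, the functor $B'\mapsto\Tang_N^{\nu|_{B'}}$ therefore carries open covers to colimits of pointed presheaves, up to local maps.
Also $\Tang_N^\nu$ depends continuously on smooth bundle maps that are fiberwise isometries, so it is homotopy invariant.
Taking a good cover shows that the assembly map
\begin{equation}\label{assembly}
\colim_{b\in B}\Tang_N^{\nu_b}\longrightarrow\Tang_N^\nu
\end{equation}
is local.
Filtered colimits extend this to all spaces over $\sBO(k)$.
This proves part~(1).

\medskip\noindent{\bf Stabilization.}
Let $\cG$ be a dagger tower.
Part~(1) gives a local system on $\sBO(k)$,
\[
\mathcal L_k\colon V\mapsto\Map_\ast\bigl(\Tang_{n+k}^V,\cG^k\bigr),
\]
with fiber $(\Omega^k\cG^k)(0)\simeq\cG^0(0)$.
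The natural maps $\Tang^V_{n+k}\to\Omega\Tang_{n+k+1}^{\RR\oplus V}$ give maps $\mathcal L_{k+1}|_{\sBO(k)}\to\mathcal L_k$.
They carry the positively framed point to the positively framed point, so they are equivalences.
The $\mathcal L_k$ therefore assemble into a local system $\mathcal L$ on $\sBO$.
This is the action of $\sO$.

Filtered colimits of Segal sheaves are computed levelwise, so $\Omega$ preserves them.
Hence $\Bord_n^B$ is the tower freely generated by the sequence $(\Tang_{n+k}^{B_k})_k$ with its structure maps.
Since $B=\colim_kB_k$, we conclude that
\[
\Map(\Bord_n^B,\cG)\simeq\lim_k\Map_\ast\bigl(\Tang_{n+k}^{B_k},\cG^k\bigr)\simeq\lim_k\lim_{B_k}\mathcal L\simeq\lim_B\mathcal L\simeq\Map_{\sO}\bigl(\widetilde B,\cG^0(0)\bigr).
\]
Stable framings are the case $B=\ast$.
\qed

\subsection{Proof of Corollary~\ref{maincor}}\label{sec.cor}
Forgetting transversality maps $\Tang_N^\nu$ to the presheaf of all continuous maps to $\Th(\nu)$.
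That presheaf is equivalent to the constant one at $\Th(\nu)$.
So, for each pointed space $X$, there is a map
\[
\Map_\ast(\Th(\nu),X)\longrightarrow\Map_\ast(\Tang_N^\nu,X).
\]
When the base is a point, Theorem~\ref{main2}(1) identifies it with the identity of $\Omega^kX$.
By~\eqref{assembly}, it is an equivalence in general.
These maps are compatible with stabilization.
Taking $X=\Omega^\infty\Sigma^k\cE$ and passing to the limit over $k$ gives $\Map(MB,\cE)\simeq\Map(\Bord_n^B,\cE)$.
\qed

\end{document}
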